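\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Minimax estimation of discontinuous optimal transport maps: From few atoms to arbitrary targets}
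\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the optimal transport map from $P$ to $Q$ can be recovered from $n$ samples of each measure, when $P$ has a density bounded above and below on a convex body in $\R^d$. Pooladian, Divol and Niles-Weed showed that for a fixed, finitely supported $Q$, the entropic estimator has squared $L^2$ risk $O(n^{-1/2})$. We find the minimax rate, up to logarithms, for all targets supported in a ball. If $d\ge3$ and $Q$ has at most $J\le\infty$ support points, the same estimator has risk $O(\min\{J,n\}^{1/2-1/d}\,n^{-1/2})$, uniformly in the weights and positions of the points. If $Q$ lies on finitely many $k$-dimensional surfaces, $k$ replaces $d$. On curves the rate is $n^{-1/2}$, and in dimension two it is $n^{-1/2}$ up to a logarithm. We prove lower bounds that match up to logarithmic factors, even when $P$ is known. In particular, for $d\ge 3$ the minimax exponent for arbitrary targets is $1/d$, half of the exponent for bi-Lipschitz maps.
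\end{abstract}

\section{Introduction}

Let $P$ and $Q$ be compactly supported probability measures on $\R^d$, the first of which has a density. Among the maps $T$ that push $P$ forward to $Q$, exactly one minimizes $\int\|x-T(x)\|^2\dd P(x)$, and it is the gradient of a convex function \cite{Bre91}. We write $T_0$ for this \emph{optimal transport map}. The statistical problem is to recover it from independent samples $X_1,\dots,X_n\sim P$ and $Y_1,\dots,Y_n\sim Q$, and the usual measure of accuracy is the risk $\E\|\hat T-T_0\|^2_{L^2(P)}$.

Most of the theory assumes that $T_0$ is regular. H\"utter and Rigollet \cite{HR21} found the minimax rates over smoothness classes, and Manole et al.\ \cite{MBNW24} showed that simple plug-in estimators reach the rate $n^{-2/d}$ when $T_0$ is bi-Lipschitz and $d\ge5$. These assumptions fail as soon as a connected source is sent to a disconnected target.

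Pooladian, Divol and Niles-Weed \cite{PDN23} went beyond this framework in the \emph{semi-discrete} case, where $Q$ has $J<\infty$ atoms. Their main theorem says that the entropic estimator $\hat T_\eps$ of \cite{Seg18,PN21}, with $\eps\asymp n^{-1/2}$, satisfies
\begin{equation}\label{eq:pdn}
\E\|\hat T_\eps-T_0\|^2_{L^2(P)}\le C(P,Q)\,n^{-1/2}\qquad\text{for $n$ large enough.}
\end{equation}
They also showed that no estimator does better than $n^{-1/2}$ on targets with two atoms. The constant in \eqref{eq:pdn} depends on $J$, on the smallest weight of $Q$ and, through their approximation bound, on the positions of the atoms. Thus \eqref{eq:pdn} does not tell us the price of having many atoms, and it does not extend to targets that are not discrete.

Recent stability inequalities \cite{CPP26,Mer26,For26} give rates for arbitrary targets. These rates are never faster than $n^{-1/4}$, so they do not recover \eqref{eq:pdn}, and we know of no lower bound that matches them. The purpose of this paper is to find the rate in the whole range from two atoms to arbitrary measures.

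\subsubsection*{Main Contributions}
We keep the assumption of \cite{PDN23} on $P$. Let $Q$ be supported in a ball, on at most $J\in\{2,3,\dots,\infty\}$ points, and on finitely many $k$-dimensional surfaces. The choice $J=\infty$, $k=d$ allows every measure on the ball. For $n\ge2$, set
\begin{equation}\label{eq:rate}
N=\min\{J,n\},\qquad
r_k(n,J)=\frac1{\sqrt n}\times
\begin{cases}
1&k=1,\\
\log N&k=2,\\
N^{1/2-1/k}&k\ge3.
\end{cases}
\end{equation}
\begin{enumerate}
\item We prove that the entropic estimator has risk $O(r_k(n,J))$, both in squared $L^2$ loss and in $L^1$ loss (Theorem~\ref{thm:main}). The constant does not involve $J$, the weights, or the distances between atoms, and the estimator needs neither $J$ nor $k$. For arbitrary targets in dimensions two and three, the rate improves from $n^{-1/4}$ to $n^{-1/2}\log n$ and $n^{-1/3}$.
\item We show that $r_k(n,J)$ is the minimax rate in squared $L^2$ loss, up to a power of $\log N$, for all $n$, $J$ and $k$ (Theorem~\ref{thm:lower}). For arbitrary targets and $d\ge3$, the minimax risk lies between constant multiples of $n^{-1/d}(\log n)^{-3}$ and $n^{-1/d}$. In $L^1$ loss, and for $k\neq2$, the rate is exact (Proposition~\ref{prop:L1}).
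\item The upper bound comes from a multiscale form of strong convexity for the semi-dual problem, valid for every target (Proposition~\ref{prop:multiscale}). It gives the fast rate $r_k(n,J)^2$ for the excess semi-dual objective (Theorem~\ref{thm:fast}).
\end{enumerate}

\subsubsection*{Notation}
We write $B(0;R)$ for the closed Euclidean ball, $e_1,\dots,e_d$ for the canonical basis, and $x[a]$ for the $a$th coordinate of $x$. The empirical measures of the two samples are $P_n$ and $Q_n$. The constants $C$, and those hidden in $\lesssim$ and $\asymp$, depend only on $d$ and on the parameters $R,p_{\min},p_{\max},k,M,\Lambda$ of Section~\ref{sec:upper}. They never depend on $n$, $J$ or $\eps$.

\section{Background on optimal transport}

\subsection{The semi-dual problem}
Let $P$ have a density and compact support $\Omega\subseteq B(0;R)$, and let $Q$ have support $\cY\subseteq B(0;R)$. Let $\Psi$ be the set of convex $R$-Lipschitz functions on $\R^d$ that vanish at the origin. For $\psi\in\Psi$, put
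\[
\psi^*(x)=\max_{y\in\cY}\{\ip xy-\psi(y)\},\qquad F(\psi)=\int\psi^*\dd P+\int\psi\dd Q.
\]
By Kantorovich duality and Brenier's theorem \cite[Chapter 1]{San15}, $F$ has a minimizer $\psi_0\in\Psi$, and $T_0=\nabla\phi_0$ with $\phi_0=\psi_0^*$. After a modification on a null set, $T_0(x)$ belongs to $\cY$ and attains the maximum defining $\phi_0(x)$, for every $x\in\Omega$.

We call $\Gamma(\psi)=F(\psi)-F(\psi_0)$ the \emph{excess} of $\psi$. We also write
\[
v_\psi=\psi^*-\phi_0,\qquad w_\psi=(\psi_0-\psi)\circ T_0,\qquad G_\psi=v_\psi-w_\psi.
\]
Then
\begin{equation}\label{eq:gap}
G_\psi(x)=\psi^*(x)+\psi(T_0(x))-\ip{x}{T_0(x)}\ge0,\qquad \int G_\psi\dd P=\Gamma(\psi).
\end{equation}
The functions $v_\psi$ and $w_\psi$ are bounded by $2R^2$. In the supremum norm, both are $1$-Lipschitz functions of $\psi|_\cY$. The empirical counterpart of the excess is
\[
\Gamma_n(\psi)=\int(\psi^*-\phi_0)\dd P_n+\int(\psi-\psi_0)\dd Q_n.
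\]

\subsection{The entropic Brenier map}
Let $\cY_n\subseteq\cY$ be the set of distinct points among $Y_1,\dots,Y_n$. For $\chi:\cY_n\to\R$ and $\eps>0$, let
\[
\Phi_\eps\chi(x)=\eps\log\sum_{y\in\cY_n}e^{(\ip xy-\chi(y))/\eps},\qquad
\Phi_0\chi(x)=\max_{y\in\cY_n}\{\ip xy-\chi(y)\}.
\]
These functions are convex and $R$-Lipschitz, and $\Phi_\eps\chi\ge\Phi_0\chi$. The estimator is
\begin{equation}\label{eq:estimator}
\hat T_\eps=\nabla\Phi_\eps\hat\chi,\qquad\text{where $\hat\chi$ minimizes }\ \chi\mapsto\int\Phi_\eps\chi\dd P_n+\int\chi\dd Q_n.
\end{equation}
For $\eps>0$ this is the entropic Brenier map from $P_n$ to $Q_n$, as computed by Sinkhorn's algorithm; see \cite[Appendix A]{PDN23}. For $\eps=0$, with any measurable choice of minimizer, it is the estimator of \cite{CPP26}.

\subsection{Related work}\label{sec:related}
In the semi-discrete case, work after \cite{PDN23} includes limit laws \cite{SGK23}, stability bounds \cite{DNP25}, and stochastic gradient methods that attain the rate $n^{-1/2}$ \cite{GGVW25}. These results treat the discrete target as fixed, or impose conditions on its atoms. Bansil and Kitagawa \cite{BK22} bound the mass that changes cell by a multiple of $J$ times the $\ell^1$ change in the weights. When $P$ is known, this gives a risk of order $J^{3/2}n^{-1/2}$.

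For general targets, Cazelles, Pauwels and Portales \cite{CPP26} proved an $L^1$ rate of about $n^{-1/(4d)}$ and left open whether it can be improved. M\'erigot \cite{Mer26} proved that maps are $\frac14$-H\"older in $L^2(P)$ with respect to the $W_1$ distance between targets, and Ford \cite{For26} allowed both marginals to vary. This gives a squared $L^2$ risk of order $n^{-1/(2d)}$ for $d\ge3$. These three papers assume less about $P$ than we do. For uniform and log-concave sources, there is also a $\frac13$-H\"older bound in $W_2$ \cite{OAI26,LM26}.

The best rates we can extract from this literature come from the coercivity inequalities of \cite{Mer26,For26}, which bound the loss by the square root of the excess. The excess can in turn be bounded by the supremum of the empirical process over Lipschitz convex functions \cite{Chi20,HSM24}. The outcome is $n^{-1/k}$ for $k\ge5$, $n^{-1/4}\sqrt{\log n}$ for $k=4$, and $n^{-1/4}$ for $k\le3$. We therefore claim no novelty for our upper bound when $k\ge5$ and $J\ge n$. This argument cannot go below $n^{-1/4}$, because the supremum is at least of order $n^{-1/2}$. As for lower bounds in squared $L^2$ loss, those we know of under our assumptions are of order at most $\max\{n^{-1/2},n^{-2/d}\}$ \cite{PDN23,HR21}.

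\section{Statistical performance of the entropic estimator for general targets}\label{sec:upper}

The assumption on the source is that of \cite{Del22,PDN23}.
\begin{itemize}
\item[\textbf{(A)}] $P$ is supported on a compact convex set $\Omega\subseteq B(0;R)$, on which its density takes values in $[p_{\min},p_{\max}]\subset(0,\infty)$.
\end{itemize}
The assumption on the target only records its size and its dimension.
\begin{itemize}
\item[\textbf{(C)}] The support $\cY$ of $Q$ lies in $B(0;R)$ and has at most $J\in\{2,3,\dots,\infty\}$ points. It is covered by the images of $M$ maps $g:[0,1]^k\to\R^d$ of class $C^1$ such that $\|g\|\le\Lambda$, $\|Dg\|\le\Lambda$, and $Dg$ is $\Lambda$-Lipschitz.
\end{itemize}
\emph{Every} probability measure on $B(0;R)$ satisfies \textbf{(C)} with $k=d$, $M=1$ and $\Lambda=2R\sqrt d$. Let $\sep(Q)$ be the infimum of the distances between distinct points of $\cY$, and define
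\[
b_\eps=\min\Big\{\eps\log N,\ \frac{N\eps^2}{\sep(Q)}\Big\},
\]
where the second term is omitted if $\sep(Q)=0$. Our main upper bound is the following.

\begin{theorem}\label{thm:main}
Assume \textbf{(A)} and \textbf{(C)}. For all $n\ge2$ and $\eps\ge0$,
\[
\frac1{2R}\,\E\|\hat T_\eps-T_0\|^2_{L^2(P)}\le\E\|\hat T_\eps-T_0\|_{L^1(P)}\lesssim r_k(n,J)+\sqrt{b_\eps}.
\]
In particular, both risks are $O(r_k(n,J))$ whenever $\eps\lesssim r_k(n,J)^2/\log N$.
\end{theorem}

\begin{remark}[Choice of $\eps$]
Any $\eps\le1/(n\log n)$ works for all $J$ and $k$ at once. For the choice $\eps\asymp n^{-1/2}$ of \cite{PDN23} and finite $J$, the theorem gives $r_k(n,J)+\sqrt{J/(n\sep(Q))}$. It therefore contains \eqref{eq:pdn}, for every $n\ge2$ and with no dependence on the weights.
\end{remark}

\begin{remark}[Unions of manifolds]
One motivation given in \cite{PDN23} is data lying on several disjoint manifolds of different dimensions. A finite union of compact $C^2$ manifolds satisfies \textbf{(C)} with $k$ the largest of their dimensions. No assumption is needed on how $Q$ distributes its mass over them.
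\end{remark}

The proof has three ingredients. The first controls the effect of regularization.

\begin{lemma}\label{lem:smoothing}
Assume \textbf{(A)} and \textbf{(C)}. For every $\chi:\cY_n\to\R$, we have $\int(\Phi_\eps\chi-\Phi_0\chi)\dd P\lesssim b_\eps$.
\end{lemma}

The second says that an approximate subgradient is close to the gradient. It is a form of the coercivity inequalities of \cite{Mer26,For26}; see also \cite{CPP26}. We include a short proof for completeness.

\begin{lemma}\label{lem:coercive}
Assume \textbf{(A)}. Let $f:\R^d\to\R$ be convex and $R$-Lipschitz. Let $S:\Omega\to B(0;R)$ and $G:\Omega\to[0,\infty)$ be measurable, with
\[
f(x')\ge f(x)+\ip{S(x)}{x'-x}-G(x)\qquad\text{for all }x,x'\in\Omega.
\]
Then $\|\nabla f-S\|_{L^1(P)}\lesssim(\int G\dd P)^{1/2}$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:approx}. The third ingredient, which carries most of the work, is a fast rate for the excess.

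\begin{theorem}\label{thm:fast}
Assume \textbf{(A)} and \textbf{(C)}. For all $n\ge2$,
\[
\E\sup_{\psi\in\Psi}\{\Gamma(\psi)-2\Gamma_n(\psi)\}\lesssim r_k(n,J)^2.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inequality holds because both maps take values in $B(0;R)$. Add a constant to $\hat\chi$ so that $\min_\Omega\Phi_0\hat\chi=0$, and set
\[
\hat\psi(y)=\max_{x\in\Omega}\{\ip xy-\Phi_0\hat\chi(x)\}.
\]
Then $\hat\psi\in\Psi$ and $\hat\psi\le\hat\chi$ on $\cY_n$. The latter gives $\hat\psi^*\ge\Phi_0\hat\chi$, and the definition of $\hat\psi$ gives the reverse inequality on $\Omega$. Hence $\hat\psi^*=\Phi_0\hat\chi\le\Phi_\eps\hat\chi$ on $\Omega$. Comparing $\hat\chi$ with the restriction of $\psi_0$ in \eqref{eq:estimator}, we get
\[
\int\hat\psi^*\dd P_n+\int\hat\psi\dd Q_n\le\int\Phi_\eps\hat\chi\dd P_n+\int\hat\chi\dd Q_n\le\int\Phi_\eps\psi_0\dd P_n+\int\psi_0\dd Q_n.
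\]
Since $\Phi_0\psi_0\le\phi_0$, it follows that $\Gamma_n(\hat\psi)\le\int(\Phi_\eps\psi_0-\Phi_0\psi_0)\dd P_n$. Conditioning on $Q_n$ and using Lemma~\ref{lem:smoothing} gives $\E\Gamma_n(\hat\psi)\le Cb_\eps$. By Theorem~\ref{thm:fast},
\[
\E\Gamma(\hat\psi)\lesssim r_k(n,J)^2+b_\eps.
\]

Now let $f=\Phi_\eps\hat\chi$ and $G(x)=f(x)+\hat\psi(T_0(x))-\ip x{T_0(x)}$. For $x,x'\in\Omega$,
\[
f(x')\ge\hat\psi^*(x')\ge\ip{x'}{T_0(x)}-\hat\psi(T_0(x))=f(x)+\ip{T_0(x)}{x'-x}-G(x).
\]
In particular $G\ge0$. By \eqref{eq:gap} and Lemma~\ref{lem:smoothing}, $\int G\dd P\le\Gamma(\hat\psi)+Cb_\eps$. Lemma~\ref{lem:coercive} with $S=T_0$ and Jensen's inequality finish the proof.
\end{proof}

\subsection*{Proof sketch of Theorem~\ref{thm:fast}}
The strong convexity used in \cite{PDN23} bounds the variance of $\psi-\psi_0$ by the excess. It confines the potentials of excess at most $\delta^2$ to a ball of radius $C\delta$ in $L^2(Q)$, and over such a ball the empirical process can be as large as $\delta\sqrt{J/n}$. To do better, we show that these potentials are much closer than $\delta$ to subspaces of low dimension.

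\begin{proposition}\label{prop:multiscale}
Assume \textbf{(A)} and \textbf{(C)}. For each $t\in(0,1]$ there is a subspace $V_t\subset L^2(P)$, containing the constants, with $\dim V_t\lesssim\min\{J,t^{-k/2}\}$ and the following property. For every $\psi\in\Psi$ and $f\in\{v_\psi,w_\psi\}$, there is $a\in V_t$ such that
\[
\int\frac{(f-a)^2}{t+|f-a|}\dd P\lesssim\Gamma(\psi).
\]
Moreover, $\Var_P(f)\lesssim\Gamma(\psi)$.
\end{proposition}

Apart from the term $|f-a|$ in the denominator, these are the approximation properties of a function of $k$ variables whose gradient has $L^2$ norm $\sqrt{\Gamma(\psi)}$. The space $V_t$ consists of step functions on a partition of $\Omega$ into convex cells, on each of which $\phi_0$ is within $t$ of an affine function. The cells adapt to the singularities of $T_0$, which is why no regularity is needed. Proposition~\ref{prop:multiscale} is proved in Appendix~\ref{app:convexity}.

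In Appendix~\ref{app:fluct} we chain over the scales $t=4^{-j}$. On $\{\Gamma\le\delta^2\}$, the leading contribution of scale $j$ is about $\delta\,2^{-j}\sqrt{\min\{J,2^{jk}\}/n}$. Summing over $j$ gives $\delta\, r_k(n,J)$, and a peeling argument then yields Theorem~\ref{thm:fast}.

\section{Rate optimality of the entropic estimator}\label{sec:lower}

Let $\mathcal P$ be the set of probability measures on $[-\frac12,\frac12]^d$ with density between $3/5$ and $5/3$. For $1\le k\le d$, let $\mathcal Q_{k,J}$ be the set of probability measures on $[-1,1]^k\times\{0\}^{d-k}$ with at most $J$ support points. For $s\in\{1,2\}$, define
\[
\cR^{(s)}_n(k,J)=\sup_{P\in\mathcal P}\ \inf_{\hat T}\ \sup_{Q\in\mathcal Q_{k,J}}\E\|\hat T-T_0\|^s_{L^s(P)}.
\]
Here the estimator is allowed to know $P$, so this quantity is at most the two-sample minimax risk over $\mathcal P\times\mathcal Q_{k,J}$. By Theorem~\ref{thm:main}, both are $O(r_k(n,J))$.

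For lower bounds we may assume that $d=k$. Indeed, take the product of a source in $\R^k$ with the uniform measure in the other coordinates. Then $T_0$ depends only on the first $k$ coordinates. Averaging $\hat T$ over the others and projecting it onto $\R^k$ does not increase either loss.

\subsection{The $L^1$ loss}
In $L^1$ loss, optimality follows from standard arguments.

\begin{proposition}\label{prop:L1}
For all $n,J\ge2$ and $s\in\{1,2\}$, we have $\cR^{(s)}_n(k,J)\gtrsim n^{-1/2}$. If $k\ne2$, then $\cR_n^{(1)}(k,J)\asymp r_k(n,J)$.
\end{proposition}

\begin{proof}
Let $P$ be uniform. The first claim is the two-point argument of \cite[Proposition 4.1]{PDN23}. Place atoms at $\pm e_1/2$, and give the first one weight $\frac12$ or $\frac12+\frac1{4\sqrt n}$. The laws of the two samples are at total variation distance at most $\frac12$, and the two maps differ by a unit vector on a set of mass $\frac1{4\sqrt n}$. Le Cam's lemma applies to both losses.

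It remains to treat $k\ge3$ and $N\ge2^k$. Let $1/h$ be the largest even integer with $m:=h^{-k}\le N$. Let $Q=\sum_iq_i\delta_{z_i}$, where the $z_i$ are the centers of the $m$ cubes of side $h$ that tile $[-\frac12,\frac12]^k$. Given $\hat T$, set
\[
\hat q_i=\frac2h\int\Big(\frac h2-\|\hat T(x)-z_i\|\Big)_+\dd P(x).
\]
The same formula with $T_0$ in place of $\hat T$ returns $q_i$. The functions $(h/2-\|\cdot-z_i\|)_+$ are $1$-Lipschitz, and at most one of them is nonzero at any point. Hence $\sum_i|\hat q_i-q_i|\le(4/h)\|\hat T-T_0\|_{L^1(P)}$.

Group the atoms in pairs, and give each pair the weights $(1\pm\sigma)/m$ in either order, with $\sigma=\frac14\sqrt{m/n}$. Switching one pair moves $Q$ by at most $4\sigma^2/m=1/(4n)$ in squared Hellinger distance. By Assouad's lemma \cite[Theorem 2.12]{Tsy09}, $\E\sum_i|\hat q_i-q_i|\gtrsim\sigma$ for one of these targets. The $L^1$ risk is thus at least of order $h\sigma\asymp r_k(n,J)$.
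\end{proof}

\subsection{The squared $L^2$ loss}
The errors forced by the preceding proof have size $h$, so squaring them costs a factor $h$. At $J=n$ one obtains only $n^{-2/k}$. The next theorem shows that the squared $L^2$ loss is nevertheless almost as hard as the $L^1$ loss.

\begin{theorem}\label{thm:lower}
Let $3\le k\le d$. For all $n\ge2$ and $2\le J\le\infty$,
\[
\cR^{(2)}_n(k,J)\gtrsim N^{-1/k}\min\Bigg\{\sqrt{\frac N{n\log N}},\ \frac1{(\log N)^3}\Bigg\}.
\]
\end{theorem}

Together with Theorem~\ref{thm:main} and Proposition~\ref{prop:L1}, this gives the following.

\begin{corollary}
For all $1\le k\le d$, $n\ge2$ and $2\le J\le\infty$,
\[
\frac{r_k(n,J)}{(\log N)^3}\lesssim\cR^{(2)}_n(k,J)\lesssim r_k(n,J).
\]
The exponent $3$ can be replaced by $0$ if $k=1$, by $1$ if $k=2$, and by $1/2$ if $k\ge3$ and $N(\log N)^5\le n$. The same bounds hold for the two-sample minimax risk.
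\end{corollary}

The proof of Theorem~\ref{thm:lower} is in Appendix~\ref{app:lower}, and the idea is as follows. The target consists of two lattices of mesh $h$ at distance one from each other, so that $T_0$ has a jump of size one across an interface. The weights of the atoms are an affine function of many hidden integers, which are either all even or all odd. The samples do not reveal this parity. The source density oscillates near the cell boundaries, in such a way that odd integers shift these boundaries slightly further than even ones, at no cost in mass. The shifts accumulate across the lattice and tilt the interface. An estimator that misses the tilt makes an error of size one on the region swept by the interface.

\section{Conclusion}
For a source satisfying \textbf{(A)}, the worst-case difficulty of map estimation is governed by the number of support points of the target and by its dimension, and the entropic estimator adapts to both. Two questions are left open. We have not determined the logarithmic factors in squared $L^2$ loss for $k\ge2$, nor in $L^1$ loss for $k=2$. Also, the source density in Theorem~\ref{thm:lower} depends on $n$ and $J$ and oscillates quickly, as \textbf{(A)} permits. For a fixed smooth source, a faster rate in squared $L^2$ loss may be possible, although the lower bound in $L^1$ loss already holds for the uniform measure.

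\appendix

\section{Bounds on the approximation error and on the maps}\label{app:approx}

\begin{proof}[Proof of Lemma~\ref{lem:smoothing}]
Let $\eps>0$. For $y\in\cY_n$, the function $c_y(x)=\Phi_0\chi(x)-\ip xy+\chi(y)$ is convex and nonnegative, and
\[
\Phi_\eps\chi-\Phi_0\chi=\eps\log\sum_{y\in\cY_n}e^{-c_y/\eps}\le\eps\log N.
\]
Suppose now that $\sep(Q)>0$. At almost every point, exactly one of these functions vanishes, say $c_{y'}$. For $y\neq y'$, the gradient $\nabla c_y=y'-y$ has norm at least $\sep(Q)$. Using $\log(1+z)\le z$, we get almost everywhere
\[
\Phi_\eps\chi-\Phi_0\chi\le\eps\sum_y\one\{c_y>0\}e^{-c_y/\eps}\le\frac{\eps^2}{\sep(Q)}\sum_y\|\nabla e^{-c_y/\eps}\|.
\]
On any line, $e^{-c_y/\eps}$ is unimodal with values in $[0,1]$, so its total variation is at most $2$. Integrating along the coordinate directions gives $\int\|\nabla e^{-c_y/\eps}\|\dd P\le2d(2R)^{d-1}p_{\max}$. The sum has at most $N$ terms.
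\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coercive}]
Fix $\tau>0$ and a coordinate vector $e$, and let $f'$ be the right derivative of $f$ in the direction $e$. If $x$ and $x\pm\tau e$ belong to $\Omega$, the hypothesis at $x'=x\pm\tau e$ and the convexity of $f$ give
\[
f'(x-\tau e)-G(x)/\tau\le\ip{S(x)}e\le f'(x+\tau e)+G(x)/\tau.
\]
Since $f'(x)$ lies between $f'(x-\tau e)$ and $f'(x+\tau e)$, it follows that
\[
|\ip{S(x)}e-f'(x)|\le f'(x+\tau e)-f'(x-\tau e)+G(x)/\tau.
\]
On a line parallel to $e$, $f'$ is nondecreasing with values in $[-R,R]$. The integral of $f'(x+\tau e)-f'(x-\tau e)$ over the line is therefore at most $4R\tau$. As $\Omega$ is convex, the points of $\Omega$ on the line for which $x+\tau e$ or $x-\tau e$ leaves $\Omega$ have total length at most $2\tau$, and there the error is at most $2R$. Thus
\[
\int|\ip{S-\nabla f}e|\dd P\le8R(2R)^{d-1}p_{\max}\,\tau+\frac1\tau\int G\dd P.
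\]
Sum over $e$ and optimize in $\tau$.
\end{proof}

\section{Multiscale strong convexity of the semi-dual problem}\label{app:convexity}

For $t>0$, let
\[
H_t(z)=\frac{z^2}{t+|z|},\qquad [f]_t=\Big(\int H_t(f)\dd P\Big)^{1/2}.
\]
The function $H_t$ is even and convex. On $(0,\infty)$, $\sqrt{H_t(z)}$ increases and $\sqrt{H_t(z)}/z$ decreases, so $\sqrt{H_t}$ is subadditive. By Minkowski's inequality, $[\cdot]_t$ satisfies the triangle inequality. We also have, for $0\le\lambda\le1$,
\begin{equation}\label{eq:huber}
\begin{gathered}
{}[\lambda f]_t\le\sqrt\lambda\,[f]_t,\qquad [f]_{t/4}\le2[f]_t,\\
{}[f]_t^2\le\|f\|_{L^1(P)},\qquad\|f\|^2_{L^2(P)}\le(t+\|f\|_\infty)[f]_t^2.
\end{gathered}
\end{equation}

We first work on a single cell. Deriving Poincar\'e-type inequalities from the Pr\'ekopa--Leindler inequality is an idea of Bobkov and Ledoux \cite{BL00}. Related arguments give strong convexity of the semi-dual in \cite{DM23,Del22,PDN23}, and Letrouit and M\'erigot \cite{LM24} apply them on convex pieces of a domain. What we need is a version whose scale is the distance from $\phi_0$ to an affine function, whatever the shape of the cell and whatever the competitor $\psi$.

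\begin{lemma}\label{lem:local}
Let $\cK\subseteq\Omega$ be a convex set of positive volume, and let $t>0$. Suppose that $0\le\phi_0-\ell\le t$ on $\cK$ for some affine function $\ell$. For each $\psi\in\Psi$ there is a number $a\in[-2R^2,2R^2]$ such that
\[
\int_\cK H_t(v_\psi-a)\dd x\le C_0\int_\cK G_\psi\dd x,
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
We drop the subscript $\psi$. Let $\bar G$ be the Lebesgue average of $G$ over $\cK$, and let $s=t+\bar G$. Let $\mu$ be the probability measure on $\cK$ with density proportional to $e^{-(\phi_0-\ell)/s}$. Its density with respect to the uniform probability measure on $\cK$ lies in $[1/e,e]$.

Put $\psi_\lambda=(1-\lambda)\psi_0+\lambda\psi$. The function $(\lambda,x)\mapsto\psi_\lambda^*(x)$ is a maximum of affine functions, hence jointly convex. By Lemma~\ref{lem:prekopa},
\[
L(\lambda)=\log\int e^{-(\psi_\lambda^*-\phi_0)/s}\dd\mu=\log\int_\cK e^{-(\psi_\lambda^*-\ell)/s}\dd x+\text{constant}
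\]
is concave on $[0,1]$, and $L(0)=0$. Taking $y=T_0(x)$ in the definition of $\psi^*_\lambda(x)$ shows that $\psi_\lambda^*\ge\phi_0+\lambda w$. Hence, for $0<\lambda\le1$,
\[
\log\int e^{-v/s}\dd\mu=L(1)\le\frac{L(\lambda)}\lambda\le\frac1\lambda\log\int e^{-\lambda w/s}\dd\mu.
\]
The right side tends to $-s^{-1}\int w\dd\mu$ as $\lambda\to0$. With $a=\int v\dd\mu$, we obtain
\[
\log\int e^{-(v-a)/s}\dd\mu\le\frac1s\int G\dd\mu\le\frac{e\bar G}s.
\]
We apply the elementary inequality $e^{-z}-1+z\ge z^2/(2+2|z|)$ to $z=(v-a)/s$, which has mean zero under $\mu$. Since $\bar G\le s$, this gives
\[
\int H_s(v-a)\dd\mu\le2s\big(e^{e\bar G/s}-1\big)\le2e^e\,\bar G.
\]
Finally, $H_t\le2H_s+\bar G$. Indeed, $H_t(z)\le\bar G$ when $|z|\le\bar G$, and $s+|z|\le2(t+|z|)$ otherwise. The lemma follows with $C_0=4e^{e+1}+1$.
\end{proof}

Next we count the cells. The argument adapts Dudley's approximation of convex bodies by polytopes \cite{Dud74}. For $y\in\cY$, write $\ell_y(x)=\ip xy-\psi_0(y)$.

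\begin{lemma}\label{lem:cells}
Assume \textbf{(A)} and \textbf{(C)}. For $t\in(0,1]$, there is a set $\cY^t\subseteq\cY$ with at most $C\min\{J,t^{-k/2}\}$ points such that $0\le\phi_0-\max_{y\in\cY^t}\ell_y\le t$ on $\Omega$.
\end{lemma}

\begin{proof}
If $J\le t^{-k/2}$, take $\cY^t=\cY$. Otherwise, fix one of the maps $g$ in \textbf{(C)}, and consider the points $x\in\Omega$ for which $T_0(x)$ is in the image of $g$. For each of them choose $s(x)$ with $T_0(x)=g(s(x))$, and set
\[
\Theta(x)=Dg(s(x))^\top x+(R\Lambda+1)s(x)\in\R^k.
\]
Take two such points $x,x'$, with parameters $s,s'$ and images $y,y'$. We use $\ell_{y'}(x')\ge\ell_y(x')$, and then expand $g$ around $s$ and around $s'$:
\begin{align*}
\phi_0(x)-\ell_{y'}(x)&\le\ip x{g(s)-g(s')}+\ip{x'}{g(s')-g(s)}\\
&\le\ip{Dg(s)^\top x-Dg(s')^\top x'}{s-s'}+R\Lambda\|s-s'\|^2\\
&=\ip{\Theta(x)-\Theta(x')}{s-s'}-\|s-s'\|^2\\
&\le\tfrac14\|\Theta(x)-\Theta(x')\|^2.
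\end{align*}
The range of $\Theta$ lies in a ball of radius $C$ in $\R^k$, so it is a union of at most $Ct^{-k/2}$ nonempty sets of diameter at most $2\sqrt t$. Choose one point $x'$ in the preimage of each, and put $T_0(x')$ in $\cY^t$. Doing this for each of the $M$ maps proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:multiscale}]
For $y\in\cY^t$, let $\cK_y$ be the subset of $\Omega$ on which $\ell_y=\max_{y'\in\cY^t}\ell_{y'}$. These sets are convex, they partition $\Omega$ up to null sets, and $0\le\phi_0-\ell_y\le t$ on $\cK_y$. Let $V_t$ be the span of their indicators. Summing Lemma~\ref{lem:local} over the cells of positive volume and using \eqref{eq:gap}, we find $a\in V_t$ with
\[
[v_\psi-a]_t^2\le C_0\frac{p_{\max}}{p_{\min}}\Gamma(\psi).
\]
By \eqref{eq:huber}, $[v_\psi-w_\psi]_t^2\le\|G_\psi\|_{L^1(P)}=\Gamma(\psi)$, so the same $a$ works for $w_\psi$.

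For the variance, repeat this argument with the single cell $\cK=\Omega$, the constant function $\ell=\min_\Omega\phi_0$, and $t=2R^2$. Then $a$ is a constant and $\|f-a\|_\infty\le4R^2$, so the last inequality in \eqref{eq:huber} gives the claim.
\end{proof}

\section{Control of the fluctuations}\label{app:fluct}

Throughout this appendix we assume \textbf{(A)} and \textbf{(C)}, and write
\[
r=r_k(n,J),\qquad t_j=4^{-j},\qquad D_j=\min\{J,2^{jk}\},\qquad E_j=D_0+\dots+D_j.
\]
Fix $\delta>0$ and let $\Psi_\delta=\{\psi\in\Psi:\Gamma(\psi)\le\delta^2\}$. We let $(f_\psi)$ stand for either of the two centered families $(v_\psi-\int v_\psi\dd P)$ and $(w_\psi-\int w_\psi\dd P)$.

\begin{lemma}\label{lem:partitions}
There are nested partitions $\mathcal A_0=\{\Psi_\delta\},\mathcal A_1,\mathcal A_2,\dots$ of $\Psi_\delta$, with $\log|\mathcal A_j|\lesssim E_j$, such that any $\psi,\psi'$ in the same element of $\mathcal A_j$ satisfy
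\[
\|f_\psi-f_{\psi'}\|_\infty\lesssim4^{-j},\qquad\|f_\psi-f_{\psi'}\|_{L^2(P)}\lesssim2^{-j}\delta.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:multiscale}, there is $\gamma=C\delta$ with the following property. For all $\psi\in\Psi_\delta$ and $j\ge0$, we have $\|f_\psi\|_{L^2(P)}\le\gamma$, and $[f_\psi-a_{\psi,j}]_{t_j}\le\gamma$ for some $a_{\psi,j}\in V_{t_j}$. We construct the partitions so that, within each element of $\mathcal A_j$,
\begin{equation}\label{eq:induction}
\sup_\cY|\psi-\psi'|\le2R^2t_j\qquad\text{and}\qquad[f_\psi-f_{\psi'}]_{t_j}\le4\gamma.
\end{equation}
The first condition gives the bound in supremum norm, and \eqref{eq:huber} then gives the bound in $L^2(P)$. Both conditions hold for $j=0$. It suffices to show that each $A\in\mathcal A_{j-1}$ can be split into at most $e^{CD_j}$ sets satisfying \eqref{eq:induction}. We treat the two conditions separately and take the common refinement.

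\emph{First condition.} If $J<\infty$, cut the range of each value $\psi(y)$, $y\in\cY$, into four equal intervals. This produces at most $4^J$ sets. Alternatively, we argue as in \cite{HSM24}. Each $\psi\in\Psi$ is a supremum of affine functions with slopes in $B(0;R)$. For each map $g$ in \textbf{(C)}, the function $s\mapsto\psi(g(s))+R\Lambda\|s\|^2/2$ is therefore convex on $[0,1]^k$. It is also bounded and Lipschitz, uniformly in $\psi$. By Lemma~\ref{lem:bronshtein}, $\exp(Ct_j^{-k/2})=\exp(C2^{jk})$ sets suffice. We use the better of the two splittings.

\emph{Second condition.} For $\psi,\psi'\in A$, the induction hypothesis and \eqref{eq:huber} give $[f_\psi-f_{\psi'}]_{t_j}\le8\gamma$, and hence $[a_{\psi,j}-a_{\psi',j}]_{t_j}\le10\gamma$. The set
\[
U=\{a\in V_{t_j}:[a]_{t_j}\le\gamma\}
\]
is a symmetric convex body in $V_{t_j}$. By the first inequality in \eqref{eq:huber}, all the $a_{\psi,j}$ with $\psi\in A$ lie in one translate of $100U$. By comparison of volumes, this translate is covered by at most $201^{\dim V_{t_j}}\le e^{CD_j}$ translates of $U$. If $a_{\psi,j}$ and $a_{\psi',j}$ lie in the same translate of $U$, then $[f_\psi-f_{\psi'}]_{t_j}\le\gamma+2\gamma+\gamma$.
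\end{proof}

\begin{lemma}\label{lem:modulus}
Let $Z(\delta)=\sup_{\psi\in\Psi_\delta}|\Gamma_n(\psi)-\Gamma(\psi)|$. Then $(\E Z(\delta)^4)^{1/4}\lesssim\delta r+r^2$.
\end{lemma}

\begin{proof}
The supremum is measurable, because $\Psi$ is separable for the supremum norm on $\cY$. We may write $Y_i=T_0(X_i')$, where the $X_i'$ are i.i.d.\ with law $P$ and have empirical measure $P_n'$. Then
\[
\Gamma_n(\psi)-\Gamma(\psi)=\int v_\psi\dd(P_n-P)-\int w_\psi\dd(P_n'-P).
\]
It is therefore enough to bound $W=\sup_{\psi\in\Psi_\delta}|\int f_\psi\dd(P_n-P)|$ for each of the two families.

Choose a representative in each element of each $\mathcal A_j$, taking $\psi_0$ for $j=0$. Let $\pi_j\psi$ be the representative of the element containing $\psi$. Since $f_{\psi_0}=0$, for every $m\ge1$,
\[
f_\psi=\sum_{j=1}^m(f_{\pi_j\psi}-f_{\pi_{j-1}\psi})+(f_\psi-f_{\pi_m\psi}).
\]
As $\psi$ varies, the $j$th increment ranges over at most $|\mathcal A_j|$ functions. The last term is uniformly $O(4^{-m})$. Lemmas~\ref{lem:partitions} and~\ref{lem:bernstein} give
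\[
(\E W^4)^{1/4}\lesssim\sum_{j=1}^m\Big(2^{-j}\delta\sqrt{\frac{E_j}n}+\frac{4^{-j}E_j}n\Big)+4^{-m}\le\frac{\delta S_m}{\sqrt n}+\frac{S_m^2}n+4^{-m},
\]
where
\[
S_m=\sum_{j=0}^m2^{-j}\sqrt{E_j}\le\sum_{j=0}^m2^{-j}\sum_{i=0}^j\sqrt{D_i}\le2\sum_{i=0}^m\min\{2^{-i}\sqrt J,\ 2^{i(k/2-1)}\}.
\]
If $J\le n$, splitting the last sum where $2^{ik}$ passes $J$ shows that $S_m\lesssim\sqrt n\,r$ for all $m$, and we let $m\to\infty$. If $J>n$, take $m=\lceil(\log_2n)/k\rceil$. The second term of the minimum then gives $S_m\lesssim\sqrt n\,r$, and $4^{-m}\le n^{-2/k}\lesssim r^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Write $\Gamma-2\Gamma_n=2(\Gamma-\Gamma_n)-\Gamma$. Split $\Psi$ into the set $\{\Gamma\le r^2\}$ and the shells $\{4^jr^2<\Gamma\le4^{j+1}r^2\}$, $j\ge0$. This gives
\[
\sup_\Psi\,(\Gamma-2\Gamma_n)\le2Z(r)+\sum_{j\ge0}\big(2Z(2^{j+1}r)-4^jr^2\big)_+.
\]
We have $(z-a)_+\le z^4/a^3$ for $z\ge0$ and $a>0$. By Lemma~\ref{lem:modulus}, the expectation of the right side is at most a constant times
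\[
r^2+\sum_{j\ge0}\frac{(2^jr^2)^4}{(4^jr^2)^3}\lesssim r^2.\qedhere
\]
\end{proof}

\section{A lower bound for the squared $L^2$ loss}\label{app:lower}

We prove Theorem~\ref{thm:lower} with $d=k$ and $\Omega=[-\frac12,\frac12]^k$. For bounded $N$, the claimed bound is $O(n^{-1/2})$ and follows from Proposition~\ref{prop:L1}. We may therefore assume that $N$ exceeds a large constant depending on $k$.

Let $1/h$ be the largest even integer with $h^{-k}\le N$, and let $K$ be the smallest even integer with $2^K\ge4N$. Thus $h\asymp N^{-1/k}$ and $K\asymp\log N$. For a constant $c_0\le1/(8k)$ to be chosen, set
\[
\sigma=c_0\min\{(Knh^k)^{-1/2},K^{-3}\},\qquad\beta=\sigma h,\qquad\rho=(K+2)\beta,\qquad A=(h-2\rho)^{k-1}.
\]
Our aim is a lower bound of order $\beta$. Until $c_0$ is fixed, hidden constants do not depend on it. Note that
\begin{equation}\label{eq:small}
2kK\sigma\le\tfrac14,\qquad\frac{2\rho}h\le\frac1{2k},\qquad\tfrac12h^{k-1}\le A\le h^{k-1}.
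\end{equation}

\subsection{The source and the targets}
Tile $\Omega$ by cubes $C_i$ of side $h$, with centers $z_i$. Let $\varsigma_i=\sign(z_i[k])$, and define the atoms
\[
y_i=z_i+\frac{1-h}2\,\varsigma_ie_k.
\]
They lie in $[-1,1]^k$, and $|y_i[k]|\ge\frac12$. Write $i\sim j$ if $C_i$ and $C_j$ share a $(k-1)$-dimensional face. In that case, let
\[
e_{ij}=\frac{z_j-z_i}h,\qquad\tau_{ij}(x)=\Big\langle x-\frac{z_i+z_j}2,\ e_{ij}\Big\rangle,\qquad\kappa_{ij}=\frac h{\|y_j-y_i\|}.
\]
Call the face \emph{equatorial} if it lies in $\{x[k]=0\}$. For an equatorial face, $y_j-y_i=e_{ij}$ and $\kappa_{ij}=h$. For any other face, $y_j-y_i=he_{ij}$ and $\kappa_{ij}=1$.

We attach two numbers to each oriented face, both antisymmetric in $(i,j)$. The first is a shift,
\[
a_{ij}=\frac{m_j-m_i}{\|y_j-y_i\|},\qquad\text{where }m_i=\tfrac14\varsigma_iz_i[1].
\]
The second is a flux. We let $\eta_{ij}$ be the average over the face of $\ip{V}{e_{ij}}$, where
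\[
V(x)=-2x[k]\big(\tfrac14-x[1]^2\big)e_1+2x[1]\big(\tfrac14-x[k]^2\big)e_k.
\]
This field is divergence free and tangent to $\partial\Omega$, so
\begin{equation}\label{eq:divfree}
\sum_{j\sim i}\eta_{ij}=0\qquad\text{for every }i.
\end{equation}
Both $|a_{ij}|$ and $|\eta_{ij}|$ are at most $\frac14$. On an equatorial face with $e_{ij}=e_k$, we have $a_{ij}=\eta_{ij}=z_i[1]/2$.

Let $\zeta_{ij}:\R\to\R$ be the piecewise affine function that interpolates the values
\begin{equation}\label{eq:profile}
\zeta_{ij}(t)=t\quad\text{for even integers }t,\qquad\zeta_{ij}(t+a_{ij})=t+\eta_{ij}\quad\text{for odd integers }t.
\end{equation}
Its slopes lie in $[3/5,5/3]$, and $\zeta_{ji}(t)=-\zeta_{ij}(-t)$. On equatorial faces it is the identity.

Let $\cB$ be the set of points of $\Omega$ that have at least two coordinates at distance less than $\rho$ from $h\mathbb Z$. For each face, the set
\[
\Pi_{ij}=\{x\in(C_i\cup C_j)\setminus\cB:|\tau_{ij}(x)|<\rho\}
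\]
is a prism with base area $A$. Prisms of different faces are disjoint. The source $P$ is defined by the density
\[
p(x)=\zeta_{ij}'(\tau_{ij}(x)/\beta)\ \text{ on }\Pi_{ij},\qquad p(x)=1\ \text{ elsewhere in }\Omega.
\]
This does not depend on the orientation of the face. Since $\zeta_{ij}$ fixes $0$ and $\pm(K+2)$, we have $P(C_i)=h^k$ for all $i$. In particular, $P\in\mathcal P$.

Color the cubes black and white as on a chessboard. For $\omega\in\{0,1\}$, let $\Xi_\omega$ be the set of vectors $\xi=(\xi_i)$ such that $\xi_i=0$ on white cubes, while $\xi_i\in\{0,\dots,K\}$ and $\xi_i\equiv\omega\pmod2$ on black cubes. The targets are
\begin{equation}\label{eq:weights}
Q_\xi=\sum_iq_i(\xi)\delta_{y_i},\qquad q_i(\xi)=h^k+A\beta\sum_{j\sim i}\kappa_{ij}(\xi_j-\xi_i).
\end{equation}
The weights sum to one and are positive by \eqref{eq:small}, so $Q_\xi\in\mathcal Q_{k,J}$. Let $T_\xi$ be the optimal transport map from $P$ to $Q_\xi$.

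\subsection{The map determines the parity}
For a measurable map $U:\Omega\to\R^k$, define
\[
\theta(U)=\int\sign(x[1])\big(\one\{U(x)[k]<0\}-\one\{x[k]<0\}\big)\dd P(x).
\]
Since $|T_\xi(x)[k]|\ge\frac12$, the integrands for $U$ and $T_\xi$ differ only where $\|U-T_\xi\|\ge\frac12$. Hence
\begin{equation}\label{eq:theta}
|\theta(U)-\theta(T_\xi)|\le\min\big\{2\|U-T_\xi\|_{L^1(P)},\ 4\|U-T_\xi\|^2_{L^2(P)}\big\}.
\end{equation}
Let $\alpha=Ah^{1-k}/8$, so that $\alpha\ge1/16$.

\begin{lemma}\label{lem:separation}
If $c_0$ is small enough and $N$ is large enough, in terms of $k$ only, then $|\theta(T_\xi)-\omega\alpha\beta|\le\alpha\beta/4$ for all $\omega\in\{0,1\}$ and $\xi\in\Xi_\omega$.
\end{lemma}

\begin{proof}
We compare $T_\xi$ with the explicit map $\tilde T=\nabla f$, where
\[
f=\max_i\ell_i,\qquad\ell_i(x)=\ip x{y_i}-\tfrac12\|z_i\|^2-u_i,\qquad u_i=\beta(h\xi_i+\omega m_i).
\]

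\emph{Step 1: the cells of $\tilde T$.} For $i\sim j$,
\[
\ell_j-\ell_i=\|y_j-y_i\|(\tau_{ij}-s_{ij}),\qquad s_{ij}=\beta\big(\kappa_{ij}(\xi_j-\xi_i)+\omega a_{ij}\big),
\]
and $|s_{ij}|<\rho$. If $\ell_i$ is maximal at $x\in\Omega$, then $\tau_{ij}(x)<\rho$ for all $j\sim i$. This means that
\begin{equation}\label{eq:near}
x\text{ is at $\ell^\infty$ distance less than $\rho$ from }C_i.
\end{equation}
Consequently, $\tilde T=y_i$ almost everywhere on the part of $C_i$ outside $\cB$ and the prisms. On $\Pi_{ij}$, only $\ell_i$ and $\ell_j$ can be maximal. There $\tilde T=y_i$ if $\tau_{ij}<s_{ij}$, and $\tilde T=y_j$ if $\tau_{ij}>s_{ij}$.

\emph{Step 2: a transport map that agrees with $\tilde T$ outside $\cB$.} Let $S=\tilde T$ outside $\cB$, and let $S=y_i$ on $\cB\cap C_i$. On every face,
\[
\zeta_{ij}(s_{ij}/\beta)=\kappa_{ij}(\xi_j-\xi_i)+\omega\eta_{ij}.
\]
For an equatorial face, this holds because $\zeta_{ij}$ is the identity and $a_{ij}=\eta_{ij}$. For any other face it is \eqref{eq:profile}, because $\xi_j-\xi_i$ is an integer of parity $\omega$. By Step 1 and \eqref{eq:divfree},
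\[
P(S=y_i)=h^k+A\sum_{j\sim i}\int_0^{s_{ij}}\zeta_{ij}'(\tau/\beta)\dd\tau=h^k+A\beta\sum_{j\sim i}\zeta_{ij}(s_{ij}/\beta)=q_i(\xi).
\]
Thus $S$ pushes $P$ forward to $Q_\xi$.

\emph{Step 3: $\tilde T$ is close to $T_\xi$.} For a map $U$ that pushes $P$ forward to $Q_\xi$, let $G_U(x)=f(x)-\ell_i(x)$ when $U(x)=y_i$. Up to a term that does not depend on $U$, the integral $\int G_U\dd P$ equals $-\int\ip x{U(x)}\dd P$. The optimality of $T_\xi$ therefore gives $\int G_{T_\xi}\dd P\le\int G_S\dd P$.

The function $G_S$ vanishes outside $\cB$. Let $x\in\cB\cap C_i$, and let $\ell_j$ be maximal at $x$. The quantity
\[
\ell_{j'}(x)+u_{j'}=\tfrac12\|x\|^2-\tfrac12\|x-z_{j'}\|^2+\tfrac{1-h}2\varsigma_{j'}x[k]
\]
is largest for $j'=i$, so $G_S(x)\le u_i-u_j$. By \eqref{eq:near}, the cubes $C_i$ and $C_j$ touch. If $\varsigma_i=\varsigma_j$, then $|u_i-u_j|\le\beta h(K+\frac14)\le h\rho$. Otherwise $|u_i-u_j|\le\beta(hK+\frac14)\le\rho$, and $x$ belongs to $\cB_0=\cB\cap\{|x[k]|<\rho\}$. Since $p=1$ on $\cB$, a union bound gives
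\[
P(\cB)\le2k^2\rho^2/h^2,\qquad P(\cB_0)\le4k\rho^2/h.
\]
It follows that
\[
\int G_{T_\xi}\dd P\le h\rho P(\cB)+\rho P(\cB_0)\lesssim\rho^3/h\lesssim K^3\sigma\beta^2\le c_0\beta^2.
\]
The triple $(f,T_\xi,G_{T_\xi})$ satisfies the hypothesis of Lemma~\ref{lem:coercive} with $R=\sqrt k$, because $f\ge\ell_i$ for all $i$. Hence $\|\tilde T-T_\xi\|_{L^1(P)}\lesssim\sqrt{c_0}\,\beta$.

\emph{Step 4: the value of $\theta(\tilde T)$.} By \eqref{eq:near}, the integrand of $\theta(\tilde T)$ vanishes outside the slab $\{|x[k]|<\rho\}$. This slab is the union of $\cB_0$ and the $h^{1-k}$ equatorial prisms. An equatorial prism with $e_{ij}=e_k$ contributes
\[
\sign(z_i[1])\,As_{ij}=A\beta\Big(\frac\omega2|z_i[1]|+\sign(z_i[1])\,h(\xi_j-\xi_i)\Big).
\]
The average of $|z_i[1]|$ over these prisms is $\frac14$. Therefore
\[
|\theta(\tilde T)-\omega\alpha\beta|\le hK\beta+P(\cB_0)\lesssim(hK+c_0)\beta.
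\]
With Step 3 and \eqref{eq:theta}, we obtain $|\theta(T_\xi)-\omega\alpha\beta|\lesssim(hK+\sqrt{c_0})\beta$. Since $hK\to0$ as $N\to\infty$, the lemma follows.
\end{proof}

\subsection{The samples do not reveal the parity}
We use two priors with many equal moments, a method that goes back to \cite{LNS99} and was applied to Wasserstein distances in \cite{NR22}. Under the prior on $\Xi_\omega$, the black coordinates are independent, and each takes the value $s\equiv\omega\pmod 2$ with probability $2^{1-K}\binom Ks$. Let $\mathbb M_\omega$ be the resulting mixture of the laws $Q_\xi^{\otimes n}$.

\begin{lemma}\label{lem:tv}
We have $\mathrm{d_{TV}}(\mathbb M_0,\mathbb M_1)\le\frac14$.
\end{lemma}

\begin{proof}
We pass to a more informative experiment. To each black cube $b$, attach a \emph{block} of outcomes, consisting of
\begin{itemize}
\item $(b,b)$, with probability $h^k-A\beta\xi_b\sum_{j\sim b}\kappa_{bj}$;
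\item $(b,j)$ for each $j\sim b$, with probability $h^k/\deg(j)+A\beta\kappa_{bj}\xi_b$.
\end{itemize}
Here $\deg(j)\in[k,2k]$ is the number of neighbors of $j$. By \eqref{eq:weights}, the map $(b,j)\mapsto y_j$ sends this distribution to $Q_\xi$. It is thus enough to bound the total variation distance in the new experiment.

The total probability of block $b$ is at most $3h^k$ and does not depend on $\xi$. When $\xi_b=s$, the conditional law within the block has the form $\mu_s=(1+s\gamma)\mu_0$, for a function $\gamma$ with $\int\gamma\dd\mu_0=0$ and $|\gamma|\le2k\sigma$. By \eqref{eq:small}, $\mu_s$ is a probability measure for all real $s\in[0,K]$. The function $\gamma_s=\gamma/(1+s\gamma)$ is bounded by $4k\sigma$ and has mean zero under $\mu_s$.

Condition on the blocks in which the $n$ observations fall. These labels are independent of $\xi$ and have the same law under both priors. Given the labels, different blocks are independent. If block $b$ contains $m$ observations, the difference between its two mixture laws is
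\[
2^{1-K}\sum_{s=0}^K(-1)^s\binom Ks\mu_s^{\otimes m}=2^{1-K}\int_{[0,1]^K}\partial_s^K\mu_s^{\otimes m}\Big|_{s=t_1+\dots+t_K}\dd t.
\]
Since $\mu_s$ is affine in $s$, the density of $\partial_s^K\mu_s^{\otimes m}$ with respect to $\mu_s^{\otimes m}$ at $(o_1,\dots,o_m)$ is
\[
K!\sum_{I\subseteq\{1,\dots,m\},\ |I|=K}\ \prod_{i\in I}\gamma_s(o_i).
\]
The products are orthogonal in $L^2(\mu_s^{\otimes m})$, so this density has $L^1$ norm at most $K!\binom mK^{1/2}(4k\sigma)^K$. The conditional total variation distance for the block is therefore at most $K!\binom mK^{1/2}(2k\sigma)^K$.

The count $m$ is binomial, so $\E\binom mK\le(3nh^k)^K/K!$. Total variation is subadditive over independent blocks, and there are at most $N$ blocks. By Jensen's inequality and $K!\le K^K$,
\[
\mathrm{d_{TV}}(\mathbb M_0,\mathbb M_1)\le N(12k^2\sigma^2Knh^k)^{K/2}\le N(12k^2c_0^2)^{K/2}\le N2^{-K}\le\tfrac14.\qedhere
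\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $c_0$ as in Lemma~\ref{lem:separation}. The source $P$ does not depend on $\omega$ or $\xi$. Given an estimator $\hat T$, consider the test $\hat\omega=\one\{\theta(\hat T)>\alpha\beta/2\}$. By Lemma~\ref{lem:tv}, it errs with probability at least $3/8$ under one of the two priors. When it errs, Lemma~\ref{lem:separation} gives $|\theta(\hat T)-\theta(T_\xi)|\ge\alpha\beta/4$, and \eqref{eq:theta} gives $\|\hat T-T_\xi\|^2_{L^2(P)}\ge\alpha\beta/16$. Hence
\[
\max_\xi\E\|\hat T-T_\xi\|^2_{L^2(P)}\gtrsim\beta\asymp N^{-1/k}\min\Bigg\{\sqrt{\frac N{n\log N}},\ \frac1{(\log N)^3}\Bigg\}.\qedhere
\]
\end{proof}

\section{Auxiliary lemmas}

\begin{lemma}[Pr\'ekopa \cite{Pre73}]\label{lem:prekopa}
Let $\cK\subset\R^d$ be a bounded convex set of positive volume, and let $f:[0,1]\times\cK\to\R$ be bounded and convex. Then $\lambda\mapsto\log\int_\cK e^{-f(\lambda,x)}\dd x$ is concave.
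\end{lemma}

\begin{lemma}[{Bronshtein; see \cite[Corollary 2.7.10]{VW96}}]\label{lem:bronshtein}
For $t>0$, the convex functions on $[0,1]^k$ that are $L$-Lipschitz and bounded by $L$ can be covered by $\exp(C_{k,L}\,t^{-k/2})$ balls of radius $t$ in the supremum norm.
\end{lemma}

\begin{lemma}[{Bernstein's maximal inequality; see \cite[Lemmas 2.2.9 and 2.2.10]{VW96}}]\label{lem:bernstein}
If $f_1,\dots,f_m$ satisfy $\|f_i\|_{L^2(P)}\le a$ and $\|f_i\|_\infty\le b$, then, for an absolute constant $C$,
\[
\Big(\E\max_{i\le m}\Big|\int f_i\dd(P_n-P)\Big|^4\Big)^{1/4}\le C\Big(a\sqrt{\frac{\log(1+m)}n}+b\,\frac{\log(1+m)}n\Big).
\]
\end{lemma}

\end{document}
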